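\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\qand}{\quad\text{and}\quad}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

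\title[Failure of the Approximation Property for $H^\infty$]
{Failure of the Approximation Property\\
for $H^\infty$ and for Commutants of Dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B28, 46J15, 47A20}

\begin{abstract}
The algebra $H^\infty$ of bounded analytic functions on the disk
does not have the approximation property.
Neither does any non-selfadjoint, unital, weak-$*$ closed subalgebra of $L^\infty$,
nor the commutant of the Arveson dilation of any commuting row contraction
with non-zero defect.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Sarason \cite{Sar} proved that an operator commuting with the compression of the
unilateral shift to a co-invariant subspace lifts, with the same norm,
to the commutant of the shift. This commutant is $H^\infty$.
Sz.-Nagy and Foia\c{s} \cite{SF} extended the result to arbitrary contractions.
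For commuting row contractions it is due to Ball, Trent and Vinnikov \cite{BTV}
in the pure case, and to Davidson and Le \cite{DL} in general.
There the multiplier algebra of the Drury--Arveson space takes the place of $H^\infty$.

Applied to finite dimensional co-invariant subspaces, these theorems identify
finite dimensional quotients of the commutant with algebras of matrices.
One may ask whether the commutant itself can be recovered from finite dimensional
pieces by linear maps. In the weak-$*$ topology, the Fej\'er means do this.
In the norm topology the question is, already in one variable,
the approximation problem for $H^\infty$.

A Banach space has the \textit{approximation property} if the identity
is a limit of finite rank operators, uniformly on compact sets \cite{Gro}.
It has the weaker \textit{compact approximation property} if this holds with compact
operators in place of finite rank ones.
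Enflo \cite{Enf} constructed the first space without the approximation property,
and Szankowski \cite{Sza} proved that $\cB(\ell^2)$ is such a space.
The case of $H^\infty$ goes back at least to the 1970s;
see \cite{Pel,Cas} for accounts of the problem, and Brudnyi \cite{Bru}
for its relation to vector valued analytic functions.
To our knowledge it has remained open.

The closest earlier results are all positive.
Bochkarev \cite{Boc} found a basis for the disk algebra.
Jones \cite{Jon} proved that $H^1$ has the uniform approximation property,
so that BMO has the approximation property.
Bourgain and Reinov \cite{BR} showed that $H^\infty$ has the approximation
property up to a logarithmic factor.

We show that the answer is nevertheless negative.

\begin{thm}\label{T:main}
The Banach space $H^\infty$ does not have the approximation property.
It does not even have the compact approximation property.
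\end{thm}

This settles the question for all weak-$*$ closed algebras of functions.

\begin{thm}\label{T:general}
Let $\cA$ be a unital weak-$*$ closed subalgebra of a commutative von Neumann algebra.
The following are equivalent.
\begin{enumerate}
\item $\cA$ is selfadjoint.
\item $\cA$ has the approximation property.
\item $\cA$ has the compact approximation property.
\end{enumerate}
\end{thm}

It follows that the only uniform algebras with the uniform approximation
property are the algebras $C(X)$.
In the last section we return to commutant lifting, and show that
the approximation property fails for the algebra into which the theorem of
Davidson and Le lifts, whenever the dilation has a shift summand.

The proof of Theorem~\ref{T:main} follows Enflo's scheme.
We build normalized traces $\tau_k$ which equal $1$ at the identity,
tend to $0$ on compact operators, and have summable differences.
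The traces are given by kernels, and the point is that a kernel which is analytic
with mean zero in \textit{both} variables annihilates every operator.
We work on a torus whose variables are indexed by a tree.
Each vertex carries a label, which is a random sample from a Reed--Solomon
codeword \cite{RS} encoding the data of its children.
If two points have the same label at a vertex, then either they agree at its
children, or a rare accident has occurred. The accidents can be absorbed into a
kernel which is analytic in both variables.
So the trace can be moved down one level of the tree at small cost.
This way of forcing agreement far into the past was suggested by
Vershik's non-standard filtrations \cite{Ver}, although no result about them is used.

\section{Background}\label{S:back}

We write $m$ for normalized Haar measure on the circle $\bT$, and $A(\bD)$ for the
disk algebra. A free ultrafilter $\cU$ on $\bN$ is fixed throughout.

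Three standard facts about Banach spaces are needed; see \cite{Cas}.
First, suppose that the identity of $\cY$ \textit{factors through} $\cX$, meaning that
$\Psi\Phi = I$ for bounded operators $\Phi:\cY\to\cX$ and $\Psi:\cX\to\cY$.
Then the compact approximation property passes from $\cX$ to $\cY$.
Second, $\cX$ has the approximation property if and only if every compact operator
from a Banach space into $\cX$ is a norm limit of finite rank operators.
Third, every commutative C*-algebra has the approximation property.

Next consider a torus $\Omega=\bT^\ell$ whose coordinates are listed in a fixed order.
Call $\alpha\in\bZ^\ell$ \textit{positive} if it is non-zero and its last non-zero
entry is positive. Let $\cH(\Omega)$ consist of the functions in $L^\infty(\Omega)$
whose Fourier coefficients vanish except at $0$ and at positive $\alpha$.
This is the Hardy algebra of Helson and Lowdenslager \cite{HL}.
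The following facts are immediate from the Fourier series.
\begin{enumerate}
\item[(H1)] $\cH(\Omega)$ is a weak-$*$ closed algebra,
and the Haar integral is multiplicative on it.
\item[(H2)] If $g\in H^\infty$ and $g(0)=0$, and $u$ is a bounded measurable function of
the coordinates preceding $\omega_i$, then $u\,g(\omega_i)$ lies in $\cH(\Omega)$
and has mean zero.
\end{enumerate}

These algebras are related to $H^\infty$ by the familiar lacunary substitution,
as used for example by Bourgain \cite{Bou}. Fix $d\ge1$ and let
\[
 \beta(\alpha) = \sum_{i=1}^\ell \alpha_i(2d+1)^{i-1}
 \qand
 \iota(z) = \big(z,\,z^{2d+1},\dots,z^{(2d+1)^{\ell-1}}\big).
\]
On the integer points of $[-d,d]^\ell$, the map $\beta$ is injective,
$|\beta|<(2d+1)^\ell$, and $\beta(\alpha)>0$ exactly when $\alpha$ is positive.
Let $F_d$ be the product Fej\'er kernel on $\Omega$ with spectrum in this cube.
For $f\in\cH(\Omega)$ and $g\in H^\infty$, define $A_df = (F_d*f)\circ\iota$ and
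\[
 B_dg(\omega) = \int_\bT F_d\big(\omega\,\ol{\iota(z)}\big)\,g(z)\,dm(z)
 = \sum_\alpha \hat F_d(\alpha)\,\hat g(\beta(\alpha))\,\omega^\alpha .
\]
The kernel in this integral is non-negative and has integral $1$.
So $A_d:\cH(\Omega)\to H^\infty$ and $B_d:H^\infty\to\cH(\Omega)$ are contractions,
and $B_d$ vanishes on $z^DH^\infty$ for $D=(2d+1)^\ell$. Moreover,
\begin{equation}\label{E:transfer}
 B_dA_df = F_d*F_d*f \longrightarrow f \quad\text{weak-$*$ as } d\to\infty .
\end{equation}

\section{Failure of Approximation}\label{S:main}

We first construct a product $\cY$ of Hardy algebras which fails the compact
approximation property. Then we factor its identity through $H^\infty$.

For $k\ge1$, let
\[ J_k = 4^k \qand q_k = 8^{k+1}, \]
and let $\bF_k$ be the field with $q_k$ elements.
Fix a map $z\mapsto[z]_k$ of $\bT$ onto $\bF_k$ whose level sets are $q_k$ arcs
of equal length. Define the set of \textit{words}
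\[ W_k = \big(\bF_{k+1}^2\times\bF_{k+1}\big)^{J_k}\cup\{*\}, \]
where $*$ is an extra symbol.
Since $q_{k+1}\le q_k^2$, there are at most $q_k^{6J_k+1}$ words.
So we may assign to the words $y\in W_k$ distinct polynomials $P_y$ over $\bF_k$
of degree at most $6J_k$. For $y\ne y'$, the set
\[ E_{y,y'} = \big\{z\in\bT : P_y([z]_k)=P_{y'}([z]_k)\big\} \]
has measure $a\le 6J_k/q_k<2^{-k}$.
Consider the outer function with modulus $2^{-k}$ on this set and modulus
$2^{ka/(1-a)}$ elsewhere. Its value at $0$ is $1$.
It is bounded by $2$, because $ka/(1-a)\le k/(2^k-1)\le1$.
Subtracting it from $1$ gives $g_{y,y'}\in H^\infty$ such that
\begin{equation}\label{E:g}
 g_{y,y'}(0)=0,\quad |g_{y,y'}|\le3,
 \qand |1-g_{y,y'}|\le2^{-k} \ \text{ on } E_{y,y'} .
\end{equation}
We choose Borel boundary values for which these bounds hold everywhere.

Now take the rooted tree in which the root has level $1$, and each vertex $v$ of
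level $|v|=k$ has $J_k$ children $v1,\dots,vJ_k$.
For $N\ge1$, let $\Omega_N$ be the torus with two coordinates $\xi_v$ and $\zeta_v$
for each vertex with $|v|\le N$. The coordinates are ordered recursively.
Those belonging to the subtree at $v$ are listed by taking the subtree at $v1$,
then the subtree at $v2$, and so on, followed by $\xi_v$ and finally $\zeta_v$.

On $\Omega_N$, each vertex of level $k\le N$ has a \textit{word} $y_v\in W_k$
and a \textit{label} $x_v\in\bF_k^2$. These are defined by downward induction on $k$:
\begin{align*}
 y_v &= \begin{cases}
  \ * & \text{if } k=N,\\
  \ \big(x_{vj},\,[\zeta_{vj}]_{k+1}\big)_{j=1}^{J_k} & \text{if } k<N,
 \end{cases}\\
 x_v &= \big([\xi_v]_k,\ P_{y_v}([\xi_v]_k)\big).
\end{align*}
Note that $y_v$ depends only on coordinates preceding $\xi_v$,
and $x_v$ depends only on coordinates preceding $\zeta_v$.

From now on, $\Omega$ denotes the disjoint union of the tori $\Omega_N$.
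Let $\cL=L^\infty(\Omega)$, and define
\[ \cY = \big\{ f\in\cL : f|_{\Omega_N}\in\cH(\Omega_N) \text{ for all } N \big\}. \]
Let $\cY_0$ consist of those $f\in\cY$ with mean zero on every $\Omega_N$.
For $u\in\cL$, set $\bE u = \lim_{N\to\cU}\int_{\Omega_N}u$.

By a \textit{kernel} we mean a function on $\Omega\times\Omega$ which is a finite sum
\[ K(\omega,\omega') = \sum_i u_i(\omega)f_i(\omega'), \]
where $u_i$ and $f_i$ are bounded Borel functions and $f_i\in\cY$.
We write $K=\sum_i u_i\otimes f_i$. The kernels form a unital algebra.
For a bounded operator $T:\cY\to\cL$, define
\[ \ip{T,K} = \sum_i \bE\big(u_i\,Tf_i\big) . \]
By bilinearity, this does not depend on the representation of $K$.

The first lemma records the two properties of this pairing that we need.

\begin{lem}\label{L:pairing}
Let $K=\sum_i u_i\otimes f_i$ be a kernel, and let $T:\cY\to\cL$ be bounded.
\begin{enumerate}
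\item For every $k$,
$|\ip{T,K}|\le\sup\big\{\|T(K(\omega,\cdot))\| : \omega\in\Omega_N,\ N>k\big\}$.
\item If $T\cY\subset\cY$ and every $u_i$ lies in $\cY_0$, then $\ip{T,K}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For each choice of scalars $c_i$, we have
$|\sum c_i(Tf_i)(\omega)|\le\|T(\sum c_if_i)\|$ almost everywhere.
By considering a countable dense set of scalars, we find a single null set
off which this holds for all choices.
Now take $c_i=u_i(\omega)$ and integrate over $\Omega_N$.
Since $\bE$ ignores any finite number of the tori, (1) follows.
Part (2) is immediate from (H1).
\end{proof}

We now define the kernels. A prime indicates evaluation at the second
variable $\omega'$. Any function attached to a vertex $v$, such as
$\one_{\{x_v=x\}}\zeta_v$, is taken to be $0$ on the tori $\Omega_N$ with $N<|v|$.

Let $p(z)=(z+z^2)/2$.
On $\bT$ we have $1-|p|^2=|1-z|^2/4$, and $1-p=(1-z)(2+z)/2$. Hence
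\begin{equation}\label{E:p}
 |1-p(z)| \le \tfrac32|1-z| = 3\big(1-|p(z)|^2\big)^{1/2}
 \quad\text{for } z\in\bT .
\end{equation}
For a vertex $v$ of level $k$, define
\begin{align*}
 h_v &= \frac12\sum_{x\in\bF_k^2}\ \sum_{l=1}^2
   \big(\one_{\{x_v=x\}}\bar\zeta_v^{\,l}\big)\otimes
   \big(\one_{\{x_v=x\}}\zeta_v^{\,l}\big),\\
 s_v &= \frac1{J_k}\sum_{j=1}^{J_k} h_{v1}h_{v2}\cdots h_{vj},\\
 n_v &= \sum_{\substack{y,y'\in W_k\\ y\ne y'}}
   \big(\one_{\{y_v=y\}}\,g_{y,y'}(\xi_v)\big)\otimes
   \big(\one_{\{y_v=y'\}}\,g_{y,y'}(\xi_v)\big).
\end{align*}
These are kernels by (H2).
When both points lie in tori which involve $v$, the first formula says that
$h_v=p(\bar\zeta_v\zeta_v')$ if $x_v=x_v'$, and $h_v=0$ otherwise.
At most one term of $n_v$ is non-zero at any point. Thus
\[ |h_v|\le1, \quad |s_v|\le1 \qand |n_v|\le9 . \]

Define kernels $e_v$ by setting $e_v=1$ at the root, and
\[ e_{vj} = e_v\,h_{v1}\cdots h_{v(j-1)} . \]
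Then $|e_v|\le1$. Writing $\avg$ for the arithmetic mean, let
\[
 K_k = \avg_{|v|=k}\, e_vh_v \qand Z_k = \avg_{|v|=k}\, e_v(1-s_v)n_v .
\]

The next lemma is the heart of the argument.

\begin{lem}\label{L:step}
Let $k\ge2$, and set $R_k=K_k-K_{k+1}-Z_k$.
\begin{enumerate}
\item $\ip{T,Z_k}=0$ for every bounded operator $T$ on $\cY$.
\item $|R_k(\omega,\omega')|\le48\cdot2^{-k}$ for all $\omega'\in\Omega$
and all $\omega\in\Omega_N$ with $N>k$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel $e_v(1-s_v)$ is a polynomial in kernels $h_w$, where $w$ is a child
of $v$, an earlier sibling of $v$, or an earlier sibling of an ancestor of $v$.
So it is a finite sum of tensors of functions which, on each torus involving $v$,
depend only on coordinates preceding $\xi_v$.
By (H2) and \eqref{E:g}, its product with $n_v$ is a finite sum of tensors of
elements of $\cY_0$. Thus (1) follows from Lemma~\ref{L:pairing}(2).

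The mean of $e_{vj}h_{vj}$ over the children of $v$ is $e_vs_v$.
Hence $K_{k+1}$ is the mean of $e_vs_v$ over the vertices of level $k$, and
\[
 R_k = \avg_{|v|=k}\, e_v\Delta_v,
 \quad\text{where}\quad
 \Delta_v = (1-s_v)(1-n_v)-(1-h_v) .
\]
Fix $\omega\in\Omega_N$ with $N>k$, and $\omega'\in\Omega_{N'}$.
We claim that at this pair of points, for each $v$ of level $k$,
\begin{equation}\label{E:local}
 |\Delta_v| \le 21\big(1-|h_v|^2\big)^{1/2} + 6\cdot2^{-k} .
\end{equation}

If $N'<k$, then $h_v=s_v=n_v=0$, and so $\Delta_v=0$. Suppose that $N'\ge k$.
If $x_v\ne x_v'$, then $h_v=0$ and $|\Delta_v|\le2\cdot10+1=21$.
So assume that $x_v=x_v'$.
By \eqref{E:p}, it is enough to show that
\[ |(1-s_v)(1-n_v)|\le6\cdot2^{-k} . \]

First suppose that $y=y_v$ and $y'=y_v'$ are different.
Equality of the labels means that $[\xi_v]_k=[\xi_v']_k$, and that $P_y$ and $P_{y'}$
agree at this element of $\bF_k$.
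Therefore both $\xi_v$ and $\xi_v'$ lie in $E_{y,y'}$. By \eqref{E:g},
\[ |1-n_v| = \big|1-g_{y,y'}(\xi_v)\,g_{y,y'}(\xi_v')\big| \le 3\cdot2^{-k} . \]
Since $|1-s_v|\le2$, this is sufficient.

Now suppose that $y_v=y_v'$, so that $n_v=0$.
As $N>k$, this word is not $*$, and hence $N'>k$ as well.
For each child $w$ of $v$, we have $x_w=x_w'$, and
$\zeta_w$ and $\zeta_w'$ lie in a common arc of length $2\pi/q_{k+1}$.
So $|1-h_w|\le3\pi/q_{k+1}$ by \eqref{E:p}. Since $|h_w|\le1$, it follows that
\[ |1-s_v| \le 3\pi J_k/q_{k+1} \le 2^{-k} . \]
This proves \eqref{E:local}.

Finally, group the vertices of level $k$ according to their parent $u$,
and write $J=J_{k-1}$.
The sum $\sum_{j=1}^J|e_{uj}|^2(1-|h_{uj}|^2)$ telescopes, and is at most $|e_u|^2\le1$.
By the Cauchy--Schwarz inequality,
\[
 \frac1J\sum_{j=1}^J |e_{uj}|\big(1-|h_{uj}|^2\big)^{1/2} \le J^{-1/2} = 2\cdot2^{-k} .
\]
Together with \eqref{E:local}, this yields $|R_k|\le(42+6)\,2^{-k}$.
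\end{proof}

\begin{lem}\label{L:model}
There is a relatively compact set $C\subset\cY$ such that
\[ \sup_{f\in C}\|f-Tf\|\ge\tfrac12 \]
for every compact operator $T$ on $\cY$.
\end{lem}

\begin{proof}
For a bounded operator $T:\cY\to\cL$, let $\tau_k(T)=\ip{T,K_k}$.
Since $|K_k|\le1$, Lemma~\ref{L:pairing} gives $|\tau_k(T)|\le\|T\|$.
If $\omega\in\Omega_N$ and $|v|\le N$, then $h_v(\omega,\omega)=1$.
So $K_k(\omega,\omega)=1$ when $N\ge k$. Therefore $\tau_k(I)=1$ for all $k$.

Next we show that $\tau_k(T)\to0$ when $T$ is compact.
Since $\cL$ has the approximation property, $T$ is a norm limit of finite rank
operators from $\cY$ into $\cL$.
So it suffices to consider $Tf=\lambda(f)u$, where $\lambda\in\cY^*$ and $u\in\cL$.
In this case $\tau_k(T)=\lambda(f_k)$, where $f_k\in\cY$ is given by
\[ f_k(\omega') = \bE\big(u\,K_k(\cdot,\omega')\big) . \]
For fixed $\omega'$ and $|v|=k$, the function $h_v(\cdot,\omega')$ vanishes unless
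$\xi_v$ lies in one particular arc of measure $1/q_k$.
Hence $\bE|K_k(\cdot,\omega')|\le1/q_k$, and $\|f_k\|\le\|u\|/q_k\to0$.

Define
\begin{align*}
 C_1 &= \{K_2(\omega,\cdot) : \omega\in\Omega\},\\
 C_k &= \{k^2R_k(\omega,\cdot) : \omega\in\Omega_N,\ N>k\} \quad\text{for } k\ge2 .
\end{align*}
Each of these is a bounded subset of a finite dimensional subspace of $\cY$.
By Lemma~\ref{L:step}(2), the elements of $C_k$ have norm at most $48k^22^{-k}$,
which tends to $0$. So $C=\bigcup_kC_k$ is relatively compact.

Let $S$ be any bounded operator on $\cY$.
By Lemma~\ref{L:step}(1), we have $\tau_i(S)-\tau_{i+1}(S)=\ip{S,R_i}$ for $i\ge2$.
Therefore Lemma~\ref{L:pairing}(1) shows that for all $k\ge2$,
\[
 |\tau_k(S)| \le \Big(1+\sum_{i\ge2}i^{-2}\Big)\sup_{f\in C}\|Sf\|
 \le 2\sup_{f\in C}\|Sf\| .
\]
Take $S=I-T$ with $T$ compact. The left side tends to $1$.
\end{proof}

To pass to $H^\infty$, we must place infinitely many functions side by side in the disk.
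Wojtaszczyk \cite{Woj} showed that $H^\infty$ is isomorphic to its own $\ell^\infty$ sum.
The following elementary substitute is enough here, and will be used again
in the next section.

\begin{lem}\label{L:cutoff}
Given numbers $0<\delta_j<1$, there are $r_j\in[1-\delta_j,1)$ and $\chi_j\in A(\bD)$
with the following properties, where $\phi_j(z)=\frac{z-r_j}{1-r_jz}$.
\begin{enumerate}
\item On $\ol\bD$, we have $\sum_j|\chi_j|\le5$,
and $\sum_j|(1-z)\chi_j|$ converges uniformly.
\item If $g_j\in H^\infty$ with $\|g_j\|\le1$, and $G=\sum_j\chi_j\cdot(g_j\circ\phi_j)$, then
\[ |G\circ\phi_j^{-1}(z)-g_j(z)|\le\delta_j \quad\text{for } |z|\le\tfrac12 . \]
\end{enumerate}
\end{lem}

\begin{proof}
Let $t_1=1$ and $t_{j+1}=(18/\delta_j)^2t_j$. With $w=(1+z)/(1-z)$, set
\[
 \chi_j = \frac{w}{w+t_j}-\frac{w}{w+t_{j+1}}
 = \frac{w\,(t_{j+1}-t_j)}{(w+t_j)(w+t_{j+1})} .
\]
This is a rational function of $z$ with no poles in $\ol\bD$, and it vanishes at $1$.
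Since $\operatorname{Re}w\ge0$, we have $|w+t|\ge\max\{|w|,t\}$ for $t>0$.
Hence $|\chi_j|\le\min\{1,\,|w|/t_j,\,t_{j+1}/|w|\}$, and
\[
 \sum_{i<j}|\chi_i|\le\frac{2t_j}{|w|},\qquad
 \sum_{i>j}|\chi_i|\le\frac{2|w|}{t_{j+1}},\qquad
 |1-\chi_j|\le\frac{t_j}{|w|}+\frac{|w|}{t_{j+1}} .
\]
Taking the least $j\ge1$ with $|w|<t_{j+1}$ gives $\sum|\chi_i|\le5$.
The uniform convergence in (1) follows from the middle estimate, as $|(1-z)w|\le2$.

Define $r_j$ by $(1+r_j)/(1-r_j)=(t_jt_{j+1})^{1/2}$. Then $1-r_j\le\delta_j$.
In the coordinate $w$, the map $\phi_j^{-1}$ is multiplication by $(t_jt_{j+1})^{1/2}$.
If $|z|\le\frac12$, then $\frac13\le|w|\le3$.
So at the point $\phi_j^{-1}(z)$, both $t_j/|w|$ and $|w|/t_{j+1}$ are at most $\delta_j/6$.
Thus $|1-\chi_j|+\sum_{i\ne j}|\chi_i|\le\delta_j$ there, and (2) follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:main}}]
By Lemma~\ref{L:model}, it suffices to factor the identity of $\cY$ through $H^\infty$.

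Enumerate the pairs $(N,d)$ of positive integers as $j=j(N,d)$.
Let $A^{(j)}$ and $B^{(j)}$ be the contractions $A_d$ and $B_d$ of
Section~\ref{S:back} for the torus $\Omega_N$.
Choose $D_j\ge1$ so that $B^{(j)}$ vanishes on $z^{D_j}H^\infty$.
Apply Lemma~\ref{L:cutoff} with $\delta_j=2^{-D_j-j}$.
Define $\Phi:\cY\to H^\infty$ by
\[
 \Phi f = \sum_j\chi_j\cdot(g_j\circ\phi_j),
 \quad\text{where}\quad g_{j(N,d)} = A^{(j(N,d))}\big(f|_{\Omega_N}\big) .
\]
Define $\Psi:H^\infty\to\cY$ by the weak-$*$ limits
\[
 (\Psi G)|_{\Omega_N} = \lim_{d\to\cU} B^{(j(N,d))}\big(G\circ\phi_{j(N,d)}^{-1}\big) .
\]
Both maps are linear, with $\|\Phi\|\le5$ and $\|\Psi\|\le1$.

Let $\|f\|\le1$ and $G=\Phi f$.
By Lemma~\ref{L:cutoff}(2) and Cauchy's estimates, the $i$th Taylor coefficient of
$G\circ\phi_j^{-1}-g_j$ has modulus at most $2^i\delta_j$.
So this function is within $2^{D_j}\delta_j=2^{-j}$ of $z^{D_j}H^\infty$. Therefore
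\[ \big\|B^{(j)}(G\circ\phi_j^{-1})-B^{(j)}g_j\big\|\le2^{-j} . \]
For fixed $N$, the index $j(N,d)$ tends to infinity with $d$.
Hence \eqref{E:transfer} shows that $\Psi\Phi f=f$.
\end{proof}

In terms of vector valued functions, the theorem takes the following form.

\begin{cor}\label{C:vector}
There is an analytic function from $\bD$ into a Banach space which has relatively compact
range, but is not a uniform limit of analytic functions with finite dimensional range.
\end{cor}

\begin{proof}
By Theorem~\ref{T:main}, there is a compact operator $R:\cX\to H^\infty$ which is not
a norm limit of finite rank operators.
Define $F:\bD\to\cX^*$ by $F(z)(x)=(Rx)(z)$.
This is analytic, and its range is relatively compact because $R^*$ is compact.
Suppose that a finite sum $\sum_i g_i(z)\lambda_i$, with $g_i$ analytic and
$\lambda_i\in\cX^*$ linearly independent, is uniformly within $\eps$ of $F$.
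Then each $g_i$ is bounded, and the operator $x\mapsto\sum_i\lambda_i(x)g_i$ is within
$\eps$ of $R$. This is impossible for small $\eps$.
\end{proof}

\section{Non-selfadjoint Function Algebras}\label{S:general}

In this section, $\cA$ is a unital weak-$*$ closed subalgebra of a commutative
von Neumann algebra $C(X)$, and $\cA$ is not selfadjoint.
The plan is to factor the identity of $H^\infty$ through $\cA$.
We write $f_*\nu$ for the image of a measure $\nu$ under a map $f$.

The first step is an extremal argument of the kind used by Kislyakov \cite{Kis}
in his proof that proper uniform algebras are uncomplemented.

\begin{lem}\label{L:extremal}
There are $f\in\cA$ with $\|f\|\le1$ and a measure $\nu$ on $X$ annihilating $\cA$
such that the restriction of $f_*\nu$ to $\bT$ is non-zero and absolutely continuous.
\end{lem}

\begin{proof}
Since $\cA$ is weak-$*$ closed and not selfadjoint, there is a measure $\nu_0$
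which defines a weak-$*$ continuous functional and annihilates $\cA$,
while $\bar\nu_0$ does not annihilate $\cA$.
Let $c>0$ be the norm of $\bar\nu_0$ as a functional on $\cA$.
By weak-$*$ compactness, $\int f\,d\bar\nu_0=c$ for some $f$ in the unit ball of $\cA$.
By the Hahn--Banach theorem, there is a measure $\rho$ of norm $c$ such that
$\nu_1=\bar\nu_0-\rho$ annihilates $\cA$.

Since $\int f\,d\rho=\|\rho\|>0$, the measure $f_*\rho$ is non-zero and is carried by $\bT$.
But $f_*\rho=\ol{f_*\nu_0}-f_*\nu_1$.
So for $\nu=\nu_0$ or $\nu=\nu_1$, the measure $\sigma=f_*\nu$ has non-zero
restriction to $\bT$.

The measure $\sigma$ annihilates the polynomials.
So does the sum of $\sigma|_\bT$ and the Poisson sweep of $\sigma|_\bD$ to the circle.
The sweep is absolutely continuous, and so is the sum, by the F.~and M.~Riesz theorem.
Hence $\sigma|_\bT$ is absolutely continuous.
\end{proof}

The second step is to magnify this picture near a typical point of the circle.

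\begin{lem}\label{L:factor}
The identity of $H^\infty$ factors through $\cA$.
\end{lem}

\begin{proof}
Take $f$ and $\nu$ from Lemma~\ref{L:extremal}.
Let $\sigma=f_*\nu$ and $\mu=f_*|\nu|$, and let $\gamma$ be the measure $dz/2\pi i$ on $\bT$.
Apply the Lebesgue--Besicovitch differentiation theorem in the plane, relative to $m$.
It provides a point of $\bT$ and scalars $a\ne0$ and $b\ge0$ such that
\[ \eta = |\sigma-a\gamma|+|\mu-bm| \]
gives mass $o(t)$ to the disk of radius $t$ about this point, as $t\to0$.
After multiplying $f$ by a scalar of modulus one, we may assume that the point is $1$.
In particular, $\mu(\{1\})=0$.

Apply Lemma~\ref{L:cutoff} with $\delta_j=2^{-j}$.
On $\ol\bD$ we have
\[
 |\phi_j'(z)| = \frac{1-r_j^2}{|1-r_jz|^2}
 \qand |1-r_jz|\ge\max\big\{1-r_j,\ \tfrac12|1-z|\big\} .
\]
Splitting the disk into dyadic annuli about $1$ shows that $\int|\phi_j'|\,d\eta\to0$.
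By a change of variables, $(\phi_j)_*(|\phi_j'|m)=m$ and
$(\phi_j)_*(\phi_j'\gamma)=\gamma$. Therefore
\begin{equation}\label{E:blowup}
 (\phi_j)_*(|\phi_j'|\mu)\to bm \qand (\phi_j)_*(\phi_j'\sigma)\to a\gamma
 \quad\text{in norm.}
\end{equation}

For $u\in\cA$, define measures on $\ol\bD$ by
\[ \sigma_j(u) = (\phi_j\circ f)_*\big(u\cdot(\phi_j'\circ f)\,\nu\big) . \]
They annihilate the polynomials because $\nu$ annihilates $\cA$.
They also satisfy $|\sigma_j(u)|\le\|u\|\,(\phi_j)_*(|\phi_j'|\mu)$.
So by \eqref{E:blowup}, their weak-$*$ limit along $\cU$ has the form $a(Qu)\gamma$,
where $Qu\in L^\infty(\bT)$ and $\|Qu\|\le b\|u\|/|a|$.
This limit annihilates the polynomials, and hence $Qu\in H^\infty$.
Thus $Q:\cA\to H^\infty$ is a bounded operator.

In the other direction, let $g\in H^\infty$ with $\|g\|\le1$,
and let $g_j$ be its Fej\'er means.
Set $G_j=\chi_j\cdot(g_j\circ\phi_j)\in A(\bD)$ and $G=\sum_jG_j$.
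Since $\sum_j|G_j\circ f|\le5$ on $X$, the series
\[ \Lambda g = \sum_j G_j\circ f \]
converges weak-$*$ in $\cA$.
This formula defines an operator $\Lambda:H^\infty\to\cA$ of norm at most $5$.
After multiplication by $1-f$, the series converges in norm.
So $\Lambda g=G\circ f$ off the set $f^{-1}(1)$, which is $|\nu|$-null. Hence
\[ \sigma_j(\Lambda g) = (G\circ\phi_j^{-1})\cdot(\phi_j)_*(\phi_j'\sigma) . \]
The functions $G\circ\phi_j^{-1}$ are bounded by $5$ on $\ol\bD$.
By Lemma~\ref{L:cutoff}(2), they converge to $g$ for $|z|\le\frac12$,
and therefore weak-$*$ in $H^\infty$.
By \eqref{E:blowup}, the measures $\sigma_j(\Lambda g)$ converge weak-$*$ to $ag\gamma$.
That is, $Q\Lambda g=g$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:general}}]
A selfadjoint algebra $\cA$ is a commutative C*-algebra, so (1) implies (2).
Clearly (2) implies (3).
If (1) fails, then (3) fails by Lemma~\ref{L:factor} and Theorem~\ref{T:main}.
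\end{proof}

A Banach space has the \textit{uniform approximation property} if there is a constant $c$
such that every finite dimensional subspace is fixed pointwise by an operator of norm
at most $c$, whose rank is bounded in terms of the dimension of the subspace.
This implies the approximation property.
Every space $C(X)$ has it \cite{PR}, and a space has it if and only if
its dual does \cite{Hei}.

\begin{cor}\label{C:uniform}
\mbox{}
\begin{enumerate}
\item If a connected complex manifold $V$ carries a non-constant bounded analytic
function, then $H^\infty(V)$ fails the compact approximation property.
\item If $A$ is a uniform algebra on a compact space $X$ and $A\ne C(X)$, then $A^{**}$
fails the compact approximation property, and $A$ fails the uniform approximation property.
\item $L^1/H^1_0$ fails the uniform approximation property.
\end{enumerate}
\end{cor}

\begin{proof}
The algebra $H^\infty(V)$ is weak-$*$ closed in $L^\infty(V)$ and is not selfadjoint.
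The bidual $A^{**}$ is the weak-$*$ closure of $A$ in the commutative von Neumann
algebra $C(X)^{**}$. Its intersection with $C(X)$ is $A$,
so it is not selfadjoint by the Stone--Weierstrass theorem.
Theorem~\ref{T:general} applies in both cases.
The statements about the uniform approximation property follow by duality,
since $(L^1/H^1_0)^*=H^\infty$.
\end{proof}

In particular, the disk algebra fails the uniform approximation property,
in contrast with the theorem of Jones for $H^1$.

\section{Commutants of Dilations}\label{S:commutant}

Let $T=\big[T_1\ \dots\ T_n\big]$ be a row contraction,
and let $\alpha$ be the rank of the defect $I-\sum_iT_iT_i^*$.
The minimal row isometric dilation of $T$ has the form $L^{(\alpha)}\oplus S$,
where $L$ is the row of left creation operators on the full Fock space and $S$ is
of Cuntz type.
If the $T_i$ commute, the Arveson dilation \cite{Arv} has the form $M^{(\alpha)}\oplus U$,
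where $M$ is the row of coordinate multipliers on the Drury--Arveson space $H^2_n$
and $U$ is a spherical unitary. See \cite[Section~2]{DL} for both dilations.
Davidson and Le show that every operator commuting with $T$ lifts, with the same norm,
to the commutant of $M^{(\alpha)}\oplus U$.

\begin{cor}\label{C:dilation}
Let $T$ be a row contraction with $\sum_iT_iT_i^*\ne I$.
Then the commutant of its minimal row isometric dilation fails the compact
approximation property.
If the $T_i$ commute, the same is true of the commutant of its Arveson dilation.
In particular, this applies to the multiplier algebra of $H^2_n$ for every $n\ge1$.
\end{cor}

\begin{proof}
Since $\alpha\ge1$, the commutant of $L$, respectively $M$, is a corner of the
commutant of the dilation. So it suffices to treat $L$ and $M$.

In the case of $M$, let $V=M_{z_1}$, and let $\cE$ be the closed span of the powers of $z_1$.
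In the case of $L$, let $V$ be the first right creation operator, and let $\cE$ be the
closed span of the basis vectors indexed by powers of the first letter.
In each case $V$ is a completely non-unitary contraction in the commutant,
and $V|_\cE$ is the unilateral shift.
Thus $g\mapsto g(V)$ is a contraction of $H^\infty$ into the commutant.

The subspace $\cE$ reduces $M_{z_1}$, respectively $L_1$, and the restriction is
the same unilateral shift.
So compression to $\cE$ maps the commutant into the commutant of the shift,
which is $H^\infty$, and it carries $g(V)$ to $g$.
Hence the identity of $H^\infty$ factors through the commutant,
and Theorem~\ref{T:main} applies.
\end{proof}

The approximation property does not pass to or from quotients in general.
So this says nothing about the commutant of $T$ itself.
However the map $\Psi$ constructed above factors through a quotient of $H^\infty$,
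and commutant lifting identifies that quotient.

\begin{cor}\label{C:model}
There is a Blaschke product $\Theta$ such that the commutant of the compression of
the shift to $H^2\ominus\Theta H^2$ fails the compact approximation property.
\end{cor}

\begin{proof}
In the proof of Theorem~\ref{T:main}, we have
$\sum_jD_j(1-r_j)\le\sum_jD_j\delta_j<\infty$.
So there is a Blaschke product $\Theta$ with a zero of order $D_j$ at each $r_j$.
If $G\in\Theta H^\infty$, then $G\circ\phi_j^{-1}\in z^{D_j}H^\infty$ for all $j$,
and hence $\Psi G=0$.
Therefore the identity of $\cY$ factors through $H^\infty/\Theta H^\infty$.
By Sarason's theorem \cite{Sar}, this quotient is isometrically isomorphic to the
commutant in question. Now apply Lemma~\ref{L:model}.
\end{proof}

\end{document}
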